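\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\Cl}{\mathrm{Class}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\restate}[2]{\medskip\noindent\textbf{#1} (restated). \textit{#2}\medskip}

\title{An Exponential Lower Bound for Two-query\\ Locally Decodable Codes over Every Alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two-query locally decodable codes have exponential length over every alphabet. More precisely, suppose that $\cC:\Sigma^k\to\Sigma^n$ has a two-query decoder that tolerates a $\delta$ fraction of errors and recovers any message symbol with probability $1/|\Sigma|+\eps$. Then $n\ge 2^{\mathrm{poly}(\eps\delta)k}$, with no dependence on $\Sigma$. The code may be nonlinear and the decoder adaptive. Such a bound was known for linear codes and for alphabets of constant size. For general codes over large alphabets, the best bound we are aware of was quadratic.

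The proof also shows that private information retrieval from $q$ servers at download rate $1-1/q$ requires queries of length linear in the number of records, for every $q$ and every record size. In addition, for non-adaptive decoders with $q\ge3$ queries over large alphabets, we raise the Katz--Trevisan exponent from $q/(q-1)$ to $(q-1)/(q-2)$. Our main tool is a version of the equivalence classes that Ron-Zewi, Wootters and Z\'emor used to list-decode expander codes from erasures.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{locally decodable code} (LDC) allows one to recover any symbol of a message by reading a few symbols of a corrupted codeword. The central question about these codes, going back to Katz and Trevisan~\cite{KT00}, is how long they must be. Two queries is the best understood case. A two-query LDC $\cC:\Sigma^k\to\Sigma^n$ has length $2^{\Omega(k)}$ if it is binary, by a theorem of Kerenidis and de Wolf~\cite{KW04}, or if it is linear over an arbitrary field, by a theorem of Dvir and Shpilka~\cite{DS07}.

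This paper treats the case that these theorems leave open, in which the code is nonlinear and the alphabet is large. Here the method of \cite{KW04} and its refinements give $n\ge 2^{\Omega(k/|\Sigma|^2)}$~\cite{WW05,AD21}, which says nothing once $|\Sigma|\ge\sqrt k$. Beyond that point we know only of the bound $n=\Omega(k^2)$ that comes from the sampling argument of \cite{KT00}. We show that the length is exponential for all alphabets.

\paragraph{Locally decodable codes.}
A map $\cC:\Gamma^k\to\Sigma^n$ is a \emph{$(q,\delta,p)$-LDC} if there is a randomized decoder with the following property. For every $m\in\Gamma^k$, every $i\in[k]$, and every $y\in\Sigma^n$ that differs from $\cC(m)$ in at most $\delta n$ positions, the decoder on input $i$ reads at most $q$ positions of $y$ and outputs $m_i$ with probability at least $p$. Queries may be adaptive unless we say otherwise. Throughout, alphabets are finite, $K:=|\Sigma|\ge2$, $n\ge 2$, $\delta,\eps\in(0,1]$, and $\log$ is to base two.

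\paragraph{Our Results.}
The main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for every alphabet $\Sigma$, every $(2,\delta,1/|\Sigma|+\eps)$-LDC $\cC:\Sigma^k\to\Sigma^n$ satisfies
\[ n\ \ge\ 2^{(\eps\delta/2)^c\,k}. \]
\end{theorem}

This is tight up to the constant in the exponent. The Hadamard code, which lists the $2^k$ subset sums of a message in $\mathbb{Z}_K^k$, is a $(2,\delta,1-2\delta)$-LDC.

We derive Theorem~\ref{thm:main} from a statement about decoders that only narrow down the value of $m_i$. A \emph{$(\delta,\eps,\rho)$-list decoder} is defined like a two-query decoder above, except that it always outputs a set $\Lambda\subseteq\Gamma$ with $|\Lambda|\le\rho|\Gamma|$, and we require $\Pr[m_i\in\Lambda]\ge\rho+\eps$.

\begin{theorem}\label{thm:list}
There is an absolute constant $c$ for which the following holds. Let $0\le\gamma\le1/12$ and $D=48/(\eps\delta)$. If $\cC:\Gamma^k\to\Sigma^n$ has a $(\delta,\eps,K^{\gamma-1})$-list decoder, then
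\[ k\ \le\ D^c\cdot\min\{n,K\}^{c\gamma\log D}\cdot\log n. \]
\end{theorem}

Theorem~\ref{thm:main} is the case $\Gamma=\Sigma$, $\gamma=0$. Note that some relation between the list density and $K$ is necessary: with binary messages and large codeword symbols, there are two-query LDCs with $\log n$ and $\log K$ both $k^{o(1)}$~\cite{DG16}.

The list formulation also applies to decoders that make more queries, since one can make the first two queries and try all answers to the others. For example, it gives the bound of Theorem~\ref{thm:main} for every $(q,\delta,1/K+\eps)$-LDC with $\Gamma=\Sigma^{q-1}$. This is the regime of high-rate private information retrieval (PIR)~\cite{CGKS98}.

In a \emph{$q$-server PIR scheme}, each server holds the same $k$ records of $h$ bits. A user who wants record $i$ sends each server an $\ell$-bit query whose distribution does not depend on $i$. Each server returns $g$ bits, determined by its query and the records, and the user outputs the right record with probability at least $2/3$. The \emph{download rate} is $h/(qg)$. For schemes without error, the best rate tends to $1-1/q$ as $k$ grows~\cite{SJ17}.

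\begin{corollary}\label{cor:pir}
Every $q$-server PIR scheme of download rate at least $1-1/q$ has $\ell=\Omega(k)$. For $0<\gamma\le1/12$, every scheme of rate at least $1-(1+\gamma)/q$ has $\ell=\Omega(\gamma^{-1}\log(1+\gamma k))$. Here $q\ge2$ and $h,g,\ell\ge1$ are arbitrary, and the implied constants are absolute.
\end{corollary}

Rate $1-1/q$ can be achieved with $\ell=O(k\log q)$ (see \cite{TSC19}), so the first bound is tight for each fixed $q$. We do not know whether the second is tight for constant $\gamma$.

Finally, the same method applies to decoders that use $q\ge 3$ queries to recover a single symbol.

\begin{theorem}\label{thm:q}
For all $q\ge3$ and $\delta,\eps>0$ there is a $c_0$ such that the following holds whenever $\min\{n,|\Sigma|\}\ge c_0$. If $\cC:\Sigma^k\to\Sigma^n$ is a $(q,\delta,\eps)$-LDC with a non-adaptive decoder, then $k\le n^{1-1/(q-1)}\log^2n$.
\end{theorem}

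The argument of \cite{KT00} gives $k=O(n^{1-1/q})$ here. For three queries, Theorem~\ref{thm:q} improves $n=\Omega(k^{3/2})$ to $n=\Omega(k^2/\log^4k)$. Up to the logarithms, this extends Woodruff's bound for linear codes over any field~\cite{Woo12} to nonlinear codes.

\subsection{Technical Overview}

Our starting point is the erasure list-decoder for expander codes of Ron-Zewi, Wootters and Z\'emor~\cite{RWZ20}, which builds on \cite{HW18}. They call two coordinates locally equivalent if a local constraint makes each determine the other, and they chain these relations into global classes. After some pruning the classes are large, so a few guessed symbols determine most of a codeword. We use the same mechanism to compress the message of an LDC that is too short.

Suppose that $\Gamma=\Sigma$, and that the decoder computes $m_i=f(x_s,x_u)$ from the codeword $x=\cC(m)$. The symbol $x_s$ alone says little about a typical $m_i$. Since $x_u$ is no longer than $m_i$, the map $f(x_s,\cdot)$ must be nearly a bijection, and likewise $f(\cdot,x_u)$. Thus, \emph{once $m_i$ is known}, the positions $s$ and $u$ are locally equivalent: each symbol leaves few possibilities for the other.

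Now reveal $m_1,m_2,\ldots$ in order. Each symbol contributes a large matching of local equivalences. If $k\gg\log n$, then most pairs $(s,u)$ in the $i$'th matching are already joined by a chain of earlier equivalences. For such a pair, $x_s$ and $m_1,\ldots,m_{i-1}$ nearly determine $x_u$, and hence $m_i$. So a single symbol $x_s$ helps to predict a constant fraction of the message, which is impossible.

There are two differences from the setting of \cite{RWZ20}. First, our graph need not be an expander, and we replace expansion by a count of walks. Second, our equivalences are approximate, so the number of possibilities multiplies along a chain. We therefore use only short chains whose labels first decrease and then increase. These leave $n^{O(1)}K^{1/2}$ possibilities for $x_u$, which suffices when $K$ exceeds a fixed power of $n$. For smaller $K$, we apply a spectral bound to the same graph of local equivalences.

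\subsection{Related Work}

\paragraph{Work on lower bounds for local codes.}
Goldreich, Karloff, Schulman and Trevisan~\cite{GKST06} proved the first exponential bound for linear two-query codes, and \cite{DS07} removed its dependence on the field. The spectral step in Section~\ref{sec:small} follows the matrix proofs of the theorem of \cite{KW04} (see \cite{BRW08,AD21}). Deleting rows of large degree before such a step is a familiar device~\cite{AGKM23}. For binary codes with $q\ge3$ queries, bounds stronger than Theorem~\ref{thm:q} are known~\cite{KW04,AGKM23,JM25}, but these methods lose factors polynomial in the alphabet size.

Bhattacharyya, Gopi and Tal~\cite{BGT17} used a propagation argument to bound two-query locally \emph{correctable} codes over large alphabets, for decoders that never err on codewords. Their argument feeds each recovered codeword symbol into further decodings. That is not possible in an LDC, whose decoder outputs only message symbols.

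\paragraph{Work on high-rate PIR.}
The capacity of PIR is $(1+q^{-1}+\cdots+q^{1-k})^{-1}$, which exceeds $1-1/q$ by an amount exponentially small in $k$~\cite{SJ17}. Linear lower bounds on the query length were proved in \cite{TSC19,SJ20} for classes of error-free schemes that meet this capacity exactly. Corollary~\ref{cor:pir} allows both errors and a gap to capacity. At rate $1-2/q$ the situation changes: for fixed $q\ge 3$, queries of length $O(\sqrt k)$ suffice~\cite{FIKW22}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects tools and puts the decoder in a normal form. Section~\ref{sec:small} constructs the local equivalences and proves a preliminary bound that depends on $K$. Section~\ref{sec:final} removes this dependence, proving Theorem~\ref{thm:list} and Corollary~\ref{cor:pir}. Section~\ref{sec:q} proves Theorem~\ref{thm:q}.

\section{Preliminaries}\label{sec:prelim}

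From now on $m$ is uniform in $\Gamma^k$, $x=\cC(m)$, and $m_{<i}=(m_1,\ldots,m_{i-1})$. The \emph{density} of $F\subseteq\Gamma$ is $|F|/|\Gamma|$. We fix a symbol $0\in\Sigma$, and to \emph{blank} a position is to overwrite it with $0$. Since decoders work for every message, we may always decrease $k$ by fixing some message symbols.

\paragraph{Random Matrices.}
We use the following standard inequality.

\begin{theorem}[Matrix Khintchine inequality, see {\cite[Chapter 4]{Tro15}}]\label{thm:khin}
If $Y_1,\ldots,Y_k$ are fixed real symmetric $d\times d$ matrices and $\xi_1,\ldots,\xi_k$ are independent uniform signs, then
$\E\|\sum_i\xi_iY_i\|\le\sqrt{2\ln(2d)\,\|\sum_iY_i^2\|}$.
\end{theorem}

By symmetrization, independent random symmetric matrices with $\|Y_i\|\le A$ satisfy
\begin{equation}\label{eq:khin}
\E\Big\|\sum_{i=1}^k(Y_i-\E Y_i)\Big\|\le 2A\sqrt{2k\ln(2d)}.
\end{equation}

\paragraph{Guessing with a Hint.}
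A short hint cannot help to predict many symbols of a random message.

\begin{lemma}\label{lem:hint}
Let $\eta\in(0,1]$, let $W:\Gamma^k\to\Sigma^w$ be any function, and let $B=(3/\eta)K^{w/(\eta k)}$. Suppose that each set $F_i(a,m_{<i})\subseteq\Gamma$, for $i\in[k]$, $a\in\Sigma^w$ and $m_{<i}\in\Gamma^{i-1}$, has density at most $1/B$. Then
\[ \sum_{i=1}^k\Pr\big[m_i\in F_i(W(m),m_{<i})\big]\le\eta k. \]
\end{lemma}

\begin{proof}
Let $Z_a$ be the number of $i$ with $m_i\in F_i(a,m_{<i})$, and let $\lambda=\eta B>1$. For fixed $a$, revealing the symbols in order gives $\E\lambda^{Z_a}\le(1+\lambda/B)^k\le3^{\eta k}$. Hence
$\E\lambda^{Z_{W(m)}}\le\sum_a\E\lambda^{Z_a}\le K^w3^{\eta k}=\lambda^{\eta k}$.
Jensen's inequality gives $\E Z_{W(m)}\le\eta k$.
\end{proof}

\paragraph{Decoding Graphs.}
Let $L$ and $R$ be disjoint copies of $[n]$, used for the first and the second query. A \emph{state} is a pair $(v,a)\in(L\cup R)\times\Sigma$. The \emph{states of $x$} are the $2n$ states $(v,x_v)$. The next lemma replaces an adaptive decoder by graphs on the states.

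\begin{lemma}\label{lem:normal}
Suppose that $\cC$ has a $(\delta,\eps,\rho)$-list decoder, and let $D=48/(\eps\delta)$. For each $i\in[k]$ there is a bipartite multigraph $H_i$ between $L\times\Sigma$ and $R\times\Sigma$, in which each edge $e$ carries a list $\Lambda_e\subseteq\Gamma$ of density at most $\rho$, such that the following hold.
\begin{enumerate}
\item Every state has degree at most $DK$.
\item For every left state $\sigma$ and every $y\in\Sigma^R$, at most $D$ edges join $\sigma$ to $\{(u,y_u):u\in R\}$.
\item For each $m$ there is a matching $M_i(m)$ in $H_i$, on the states of $\cC(m)$, all of whose lists contain $m_i$. These matchings satisfy $\E|M_i(m)|\ge8n/D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$, and assume without loss of generality that the decoder makes exactly two queries. Draw independent coin sequences $r_1,\ldots,r_n$ for it. For $j\in[n]$ and $\pi\subseteq\{1,2\}$, the \emph{test} $(j,\pi)$ runs the decoder with coins $r_j$, with one change: for each query whose number lies in $\pi$, it reads position $j$ instead, ignores the result, and gives the decoder the answer $0$. Each of the $4n$ tests $T$ has a first position $s_T$, a second position $u_T(a)$, and an output $\Lambda_T(a,b)$, where $a,b$ are the symbols read.

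Given $m$, we select tests in steps $j=1,\ldots,n$. Let $J_j\subseteq[n]$ be the set of positions read on $x$ by the tests selected before step $j$.
\begin{itemize}
\item If $|J_j|>\delta n$, call the step successful and select nothing.
\item Otherwise, run the decoder with coins $r_j$ on $x$ with $J_j$ blanked. Call the step successful if its list contains $m_i$. If the step is successful and $j\notin J_j$, select $(j,\pi)$, where $\pi$ records which queries fell in $J_j$.
\end{itemize}
On $x$, a test selected at step $j$ avoids $J_j$ and outputs a list containing $m_i$.

Let $Z$ count the successful steps and $S$ the selected tests. Since $J_j$ is independent of $r_j$, we have $\E Z\ge\eps n$. If some $|J_j|$ exceeds $\delta n$, then $S\ge\delta n/2\ge\delta Z/2$. If not, at most $2S$ successful steps select nothing, so $S\ge Z/3$. In both cases $S\ge\delta Z/3$. We can therefore fix the coins so that $\E_mS\ge\eps\delta n/3=16n/D$.

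For each test $T$ and each $a,b\in\Sigma$, join $(s_T,a)\in L\times\Sigma$ to $(u_T(a),b)\in R\times\Sigma$ by an edge with list $\Lambda_T(a,b)$. The selected tests give a matching of size $S$ on the states of $x$. Now delete all edges at positions $s\in L$ that equal $s_T$ for more than $D$ tests $T$. Also delete all edges at positions $u\in R$ that equal $u_T(a)$ for more than $DK$ pairs $(T,a)$. This ensures Items 1 and 2. There are at most $4n/D$ positions of each kind, so each matching loses at most $8n/D$ edges, and Item 3 follows.
\end{proof}

The matchings may depend on the whole message. What matters below is that the graphs $H_i$ do not depend on it at all.

\section{A preliminary bound}\label{sec:small}

We first prove a weaker form of Theorem~\ref{thm:list}, which is already sufficient when $K$ is polynomial in $n$. In this section and the next, $\cC$ satisfies the hypotheses of Theorem~\ref{thm:list} and $\rho=K^{\gamma-1}$.

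\begin{theorem}\label{thm:prelim}
We have $k\le D^{O(1)}K^{2\gamma}\log(nK)$.
\end{theorem}

\subsection{Local equivalences}

Set
\begin{equation}\label{eq:AB}
B=3DK^{D/k},\qquad A=DK^\gamma B=3D^2K^{\gamma+D/k}.
\end{equation}
This $B$ is the one in Lemma~\ref{lem:hint} for $\eta=1/D$ and $w=1$.

\begin{definition}[Local equivalence graph]
For $i\in[k]$ and $z\in\Gamma$, a state is \emph{$(i,z)$-heavy} if it meets more than $A$ edges $e$ of $H_i$ with $z\in\Lambda_e$. The graph $H_{i,z}$ consists of the edges $e$ of $H_i$ that have $z\in\Lambda_e$ and no $(i,z)$-heavy endpoint.
\end{definition}

Thus $H_{i,z}$ has maximum degree at most $A$. Once $m_i$ is known, either end of an edge of $H_{i,m_i}$ determines the other up to $A$ possibilities. Let $M_i'(m)=M_i(m)\cap H_{i,m_i}$. We check that most matching edges survive this pruning.

\begin{lemma}\label{lem:prune}
$\sum_i\E|M_i'(m)|\ge6nk/D$.
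\end{lemma}

\begin{proof}
The lists on the edges of $H_i$ at a given state have total size at most $DK\cdot\rho|\Gamma|=DK^\gamma|\Gamma|$. So the set of $z$ for which that state is $(i,z)$-heavy has density at most $DK^\gamma/A=1/B$.

Fix $v\in L\cup R$ and apply Lemma~\ref{lem:hint} with the hint $x_v$. The expected number of $i$ for which $(v,x_v)$ is $(i,m_i)$-heavy is at most $k/D$. Each such pair $(v,i)$ removes at most one edge of $M_i(m)$. Summing over $v$, the expected loss is at most $2nk/D$, out of a total of at least $8nk/D$.
\end{proof}

\subsection{The spectral step}

Alphabets of bounded size require no pruning, and the usual matrix argument applies to them. We give the version we need in Appendix~\ref{app:bounded}.

\begin{lemma}\label{lem:bounded}
If $\cC$ has a $(\delta,\eps,\rho)$-list decoder, then $k\le200K^4\ln(4nK)/(\eps\delta)^2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:prelim}]
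If $\rho>2/D^2$, then $K\le D^3$ and Lemma~\ref{lem:bounded} suffices. If $k<D\log K$, there is nothing to prove. So assume that $\rho\le2/D^2$ and $k\ge D\log K$. The latter gives $A\le6D^2K^\gamma$.

Let $Y_i$ be the adjacency matrix of $H_{i,m_i}$. These matrices are independent, have dimension $2nK$, and have norm at most $A$. Let $\chi$ be the indicator vector of the states of $x$, so that $\|\chi\|^2=2n$ and $\chi^TY_i\chi\ge2|M_i'(m)|$.

By Item 2 of Lemma~\ref{lem:normal}, the states of any word span at most $Dn$ edges of $H_i$. Each of these edges belongs to $H_{i,z}$ for at most a $\rho$ fraction of $z$. Hence $\chi^T(\E Y_i)\chi\le2\rho Dn\le4n/D$ for every value of $\chi$. By Lemma~\ref{lem:prune} and \eqref{eq:khin},
\[ \frac{8nk}{D}\le\E\Big[\chi^T\sum_i(Y_i-\E Y_i)\chi\Big]\le4nA\sqrt{2k\ln(4nK)}. \]
Therefore $k\le A^2D^2\ln(4nK)/2\le18D^6K^{2\gamma}\ln(4nK)$.
\end{proof}

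\section{Final bound}\label{sec:final}

The factor $\log(nK)$ in Theorem~\ref{thm:prelim} comes from the number of states, and it makes the bound useless when $K\ge2^k$. In this section we handle large $K$ by chaining the local equivalences.

\begin{lemma}\label{lem:large}
If $K\ge n^{125\log D}$, then $k\le768D\,n^{24\gamma}\log n$.
\end{lemma}

Theorem~\ref{thm:list} follows at once. Indeed, if Lemma~\ref{lem:large} does not apply, then $K\le\min\{n,K\}^{125\log D}$, and we substitute this into Theorem~\ref{thm:prelim}.

\subsection{Most edges close a short chain}

Consider a multigraph whose edges have labels in $[k]$, such that the edges of each label form a matching. Fix an integer $t\ge1$. A walk is \emph{decreasing} if its labels strictly decrease, and \emph{increasing} if they strictly increase. Let $\Reach_i(v)$ be the set of endpoints of decreasing walks from $v$ that have at most $t$ edges and use only labels less than $i$. The empty walk is allowed.

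An edge $\{s,u\}$ with label $i$ is \emph{tied} if $\Reach_i(s)\cap\Reach_i(u)\ne\emptyset$, and \emph{free} otherwise. The following count is the argument used for parallel greedy spanners in \cite{BHHT25}. It rests on the existence of long monotone walks~\cite{GK73}.

\begin{lemma}\label{lem:free}
If the multigraph has $\nu$ vertices, then at most $t\nu(2\nu)^{1/t}$ of its edges are free.
\end{lemma}

\begin{proof}
Let $f$ be the number of free edges. We may assume that $f\ge t\nu$. Let $X$ be the number of decreasing walks that consist of exactly $t$ free edges.

Two distinct such walks from the same vertex have different endpoints. To see this, let $v$ be the vertex at which they first take different edges. These edges have different labels, say $i>i'$. Let $\{v,u\}$ be the one with label $i$. One walk ends in $\Reach_i(u)$ and the other in $\Reach_i(v)$, and these sets are disjoint because $\{v,u\}$ is free. Hence $X\le\nu^2$.

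On the other hand, any set of at least $t\nu/2$ edges contains a decreasing walk of length $t$. Put a token on each vertex, go through the edges in decreasing order of label, and swap the two tokens on each edge. There are at least $t\nu$ moves, so some token moves $t$ times. By deleting one edge from each walk, it follows that any edge set $E'$ contains at least $|E'|-t\nu/2$ decreasing walks of length $t$.

Keep each free edge independently with probability $p=t\nu/f$. The edges of a decreasing walk are distinct, so taking expectations gives $p^tX\ge pf-t\nu/2=t\nu/2$. Thus $p^t\ge1/(2\nu)$, which is the stated bound.
\end{proof}

\subsection{Global classes}

For a message $m$, let $G(m)$ be the multigraph on $L\cup R$ that has an edge $\{s,u\}$ with label $i$ whenever $M_i'(m)$ joins $(s,x_s)$ to $(u,x_u)$. This graph depends on all of $m$. The following sets, in contrast, can be computed from a prefix of $m$.

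\begin{definition}[Global class]\label{def:class}
Give the edges of $H_{j,m_j}$ the label $j$. For a state $\sigma$, let $\Cl_i(\sigma)$ be the set of states reachable from $\sigma$ in $\bigcup_{j<i}H_{j,m_j}$ by a decreasing walk of at most $t$ edges followed by an increasing walk of at most $t$ edges.
\end{definition}

Because we limit the walks, these classes may overlap. We need only the following properties.

\begin{observation}\label{obs:class}
Suppose that $t\le k$.
\begin{enumerate}
\item[(A)] The set $\Cl_i(\sigma)$ is determined by $\sigma$ and $m_{<i}$, and has at most $(3kA/t)^{2t}$ elements.
\item[(B)] If $\{s,u\}$ is a tied edge of $G(m)$ with label $i$, then $(u,x_u)\in\Cl_i(s,x_s)$.
\end{enumerate}
\end{observation}

\begin{proof}
A decreasing walk from a given state is specified by its set of labels and by one of at most $A$ edges at each step. So there are at most $\sum_{l\le t}\binom kl A^l\le(3kA/t)^t$ such walks with at most $t$ edges. The same holds for increasing walks, which proves (A).

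For (B), follow a decreasing walk in $G(m)$ from $s$ to a vertex of $\Reach_i(s)\cap\Reach_i(u)$, and then follow the walk from $u$ to that vertex backwards. Each step with label $j$ comes from an edge of $H_{j,m_j}$ between states of $x$.
\end{proof}

\subsection{Compressing the message}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
Let $t=\min\{\lceil\log(4n)\rceil,\lfloor1/(12\gamma)\rfloor\}$, omitting the second term if $\gamma=0$. Then $1\le t\le4\log n$, and
\[ (4n)^{1/t}\le\max\{2,(4n)^{24\gamma}\}\le16n^{24\gamma}. \]
So it suffices to show that $k<12Dt(4n)^{1/t}$. Suppose not. Decrease $k$ to $\lceil12Dt(4n)^{1/t}\rceil$, and carry out the constructions above for the resulting code.

We first show that the classes are small compared with the alphabet:
\begin{equation}\label{eq:smallclass}
A\,(3kA/t)^{2t}\le K.
\end{equation}
We have $k/t\le24D(4n)^{1/t}$, and both $\gamma$ and $D/k$ are at most $1/(12t)$. Using \eqref{eq:AB} and $D\ge48$,
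\[ 3kA/t\le216D^3(4n)^{1/t}K^{\gamma+D/k}\le D^5(4n)^{1/t}K^{1/(6t)}. \]
The left side of \eqref{eq:smallclass} is therefore at most
\[ (3kA/t)^{3t}\le D^{15t}(4n)^3K^{1/2}\le n^{60\log D+9}K^{1/2}\le K, \]
where the last step uses $K\ge n^{125\log D}$.

Now fix $s\in L$. For $a\in\Sigma$, let $F_i(a,m_{<i})$ be the union of the lists on all edges of $H_i$ that join $(s,a)$ to a state in $\Cl_i(s,a)$. By Item 2 of Lemma~\ref{lem:normal}, at most $D$ edges join any two states. So by Observation~\ref{obs:class}(A) and \eqref{eq:smallclass}, this set has density at most
\[ D\rho\,(3kA/t)^{2t}\le D\rho K/A=1/B. \]
If $s$ meets a tied edge of $G(m)$ with label $i$, then $m_i\in F_i(x_s,m_{<i})$, by Observation~\ref{obs:class}(B) and because the list on that edge contains $m_i$. Lemma~\ref{lem:hint}, with the hint $x_s$, shows that $s$ meets at most $k/D$ tied edges in expectation. Summing over $s\in L$, the expected number of tied edges is at most $nk/D$.

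By Lemma~\ref{lem:free}, $G(m)$ always has at most $2nt(4n)^{1/t}\le nk/(6D)$ free edges. So its expected number of edges is less than $2nk/D$, contradicting Lemma~\ref{lem:prune}.
\end{proof}

This completes the proofs of Theorems~\ref{thm:list} and~\ref{thm:main}.

\subsection{Application to PIR}

\begin{proof}[Proof of Corollary~\ref{cor:pir}]
We apply the usual conversion of a PIR scheme into a code~\cite{KT00,GKST06} to the first two servers only. Let $\Gamma=\{0,1\}^h$ and $\Sigma=\{0,1\}^g$. The assumption on the rate says that $h\ge(q-1-\gamma)g$, where $0\le\gamma\le1/12$.

For $j\in\{1,2\}$, let $p_j(\tau)$ be the probability that server $j$ receives the query $\tau$. It does not depend on $i$. The codeword contains $\lceil2^\ell p_j(\tau)\rceil$ copies of the answer of server $j$ to $\tau$, for each $j$ and $\tau$. Its length satisfies $2\le n\le2^{\ell+2}$.

The list decoder runs the user and reads a random copy of each of the first two answers. It outputs every record that the user could produce, with these coins, from some choice of the other $q-2$ answers. This list has density at most $2^{(q-2)g-h}\le K^{\gamma-1}$, and $K^{\gamma-1}<0.53$. Each position is read with probability at most $2^{-\ell}\le4/n$. So with $\delta=1/100$, the list contains $m_i$ with probability at least $2/3-4/100\ge K^{\gamma-1}+1/20$.

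Theorem~\ref{thm:list} now gives $k\le c'\ell\,2^{c'\gamma\ell}$ for an absolute constant $c'$. For $\gamma=0$ this is the first claim. For $\gamma>0$, put $y=c'\gamma\ell$. Then $1+\gamma k\le1+y2^y\le2^{3y}$, which is the second claim.
\end{proof}

\section{Codes with more queries}\label{sec:q}

We now turn to Theorem~\ref{thm:q}.

\restate{Theorem~\ref{thm:q}}{For all $q\ge3$ and $\delta,\eps>0$ there is a $c_0$ such that the following holds whenever $\min\{n,|\Sigma|\}\ge c_0$. If $\cC:\Sigma^k\to\Sigma^n$ is a $(q,\delta,\eps)$-LDC with a non-adaptive decoder, then $k\le n^{1-1/(q-1)}\log^2n$.}

The plan is to put $q-2$ of the queries into the hint and to treat the other two as before. In this section implied constants depend only on $q,\delta,\eps$, and $o(\cdot)$ refers to $n\to\infty$. Let $N=n^{1/(q-1)}$. Suppose that the bound fails, and decrease $k$ to $\lceil(n/N)\log^2n\rceil$, which is at most $n$.

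\paragraph{Reduction to pairs.}
As in \cite{KT00}, call a set $T$ of at most $q$ positions \emph{good} for $i$ if some function of $x_T$ equals $m_i$ with probability at least $\eps$. The empty set is not good, as we may assume $1/K<\eps$.

A maximal family of disjoint good sets covers more than $\delta n$ positions. Otherwise we could blank its union and fix coins for which the decoder succeeds on an $\eps$ fraction of the messages. The queries outside the union would then form another good set. So for each $i$ there are $\lfloor\delta n/q\rfloor$ disjoint good sets. Pad them to size exactly $q$, keeping them disjoint, and order each of them.

Choose $P\subseteq[n]$ by including each position independently with probability $1/N$. For each $i$, the number of its sets whose first $q-2$ elements lie in $P$ is binomial, with mean at least $\delta N/(2q)$. By Chebyshev's inequality, it is at least $M:=\lceil\delta N/(4q)\rceil$ with probability at least $0.9$. By Markov's inequality we can fix $P$ with $|P|\le10n/N$ for which this holds for at least half of the indices $i$.

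For these $i$, let $E_i$ be the matching formed by the last two elements of $M$ such sets. For the other $i$, let $E_i=\emptyset$. We give the edges of $E_i$ the label $i$. Each edge $e=(s,u)\in E_i$ has a function $f_e$ with
\[ \Pr[f_e(x_P,x_s,x_u)=m_i]\ge\eps. \]
Put $w=|P|+\lceil n/M\rceil$ and $B_\eta=(3/\eta)K^{w/(\eta k)}$. We note that
\begin{equation}\label{eq:sizes}
kM=\Theta(n\log^2n),\qquad w=O(k/\log^2n).
\end{equation}

\begin{claim}\label{clm:hint}
Fix $\eta\in(0,1]$, an ordering of the message symbols, and an endpoint $v(e)$ of each edge. For $e\in E_i$, let $F_e\subseteq\Sigma$ be a set of density at most $1/B_\eta$ that is determined by $x_P$, $x_{v(e)}$ and the message symbols preceding $m_i$. Then $\sum_i\sum_{e\in E_i}\Pr[m_i\in F_e]\le2\eta kM$.
\end{claim}

\begin{proof}
Sample $\lceil n/M\rceil$ independent uniform positions. Let $e(i)$ be the edge of $E_i$ whose endpoint $v(e)$ appears first in the sample, if there is one. Each edge of $E_i$ equals $e(i)$ with probability at least $1/(2M)$. For a fixed sample, apply Lemma~\ref{lem:hint} to the sets $F_{e(i)}$, using the empty set when $e(i)$ is undefined. The hint consists of the symbols of $x$ on $P$ and on the sample. Averaging over the sample proves the claim.
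\end{proof}

\paragraph{Local equivalences.}
Let $\eta=\eps/32$ and $B=B_\eta$. Given $x_P$ and $m_i$, call $(a,b)\in\Sigma^2$ a \emph{light pair} for $e\in E_i$ if $f_e(x_P,a,b)=m_i$ and each of the equations
\[ f_e(x_P,a,\cdot)=m_i,\qquad f_e(x_P,\cdot,b)=m_i \]
has at most $B$ solutions. Call the edge $e=(s,u)$ \emph{light} if $(x_s,x_u)$ is a light pair for it.

Under any map $\Sigma\to\Sigma$, the values with more than $B$ preimages have density at most $1/B$. Applying Claim~\ref{clm:hint} once for each endpoint, we obtain
\begin{equation}\label{eq:light}
\E[\text{number of light edges}]\ge\eps kM/2-4\eta kM=3\eps kM/8.
\end{equation}
We now bound the size of the alphabet in two steps.

\begin{claim}\label{clm:quasi}
$\log K=O(\log^2n)$.
\end{claim}

\begin{proof}
Apply Lemma~\ref{lem:free} to the light edges, with $t=\lceil\log(2n)\rceil$. At most $2tn=o(kM)$ of them are free.

Given $x_P$ and $m_j$, the light pairs for the edges of $E_j$ form a graph on $[n]\times\Sigma$ of maximum degree at most $B$. Define classes from these graphs as in Definition~\ref{def:class}. They are determined by $x_P$, $m_{<i}$ and the starting state, and have size at most $(3kB)^{2t}$. As in Observation~\ref{obs:class}, if $e=(s,u)\in E_i$ is light and tied, then $m_i$ belongs to
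\[ F_e=\{f_e(x_P,x_s,b):(u,b)\in\Cl_i(s,x_s)\}. \]
If $K\ge(3kB)^{3t}$, then $F_e$ has density at most $1/B$. Claim~\ref{clm:hint} then bounds the expected number of tied light edges by $\eps kM/16$, contradicting \eqref{eq:light}. Hence
\[ \log K<3t\log(3kB)=3t\log(9k/\eta)+\frac{3tw}{\eta k}\log K. \]
The first term is $O(\log^2n)$, and $3tw/(\eta k)=o(1)$ by \eqref{eq:sizes}.
\end{proof}

\begin{claim}\label{clm:const}
$K=O(1)$.
\end{claim}

\begin{proof}
By Claim~\ref{clm:quasi} and \eqref{eq:sizes} we have $K^{w/k}=O(1)$, and so $B=O(1)$. We cannot repeat the proof of Theorem~\ref{thm:prelim}, because the message symbols need not be independent given $x_P$. Instead we take our randomness from a uniform subset $V\subseteq[k]$, independent of $m$.

Given $V$ and $m$, let $x'$ be the encoding of a uniform message among those that agree with $m$ on $V$ and whose encodings agree with $x$ on $P$. Define the $n\times n$ matrix
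\[ Q(s,u)=\frac{\Pr[x'_s=x_s,\ x'_u=x_u]}{\sqrt{\Pr[x'_s=x_s]\,\Pr[x'_u=x_u]}}, \]
where the probabilities are over $x'$. This is the Gram matrix of the normalized indicators of the events $x'_s=x_s$. So it is positive semidefinite, with unit diagonal and entries in $[0,1]$. Let $S_{\rm in}$ be the sum of $Q(s,u)$ over the light edges with label in $V$, and let $S_{\rm out}$ be the sum over the other light edges.

First we show that $S_{\rm in}$ is large. Let $\theta=\eps/(8B)$. Condition on $V$, $m_V$ and $x_P$, and let $e=(s,u)$ have its label in $V$. The light pairs for $e$ are now fixed, and they form a bipartite graph of maximum degree at most $B$. Writing $\mu_s,\mu_u$ for the conditional distributions of $x_s,x_u$, we get
\[ \Pr[e\text{ is light and }Q(s,u)<\theta]\le\theta\sum_{(a,b)\text{ light}}\sqrt{\mu_s(a)\mu_u(b)}\le\theta\sum_{(a,b)\text{ light}}\frac{\mu_s(a)+\mu_u(b)}2\le\theta B. \]
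Each label lies in $V$ with probability $1/2$. So by \eqref{eq:light},
\[ \E S_{\rm in}\ge\theta\,(3\eps/16-\theta B/2)\,kM=4\beta kM,\qquad\text{where }\beta:=\theta\eps/32=\Omega(1). \]

Next we compare $S_{\rm in}$ with $S_{\rm out}$. Fix $m$. Let $Y_i$ be the adjacency matrix of the light edges in $E_i$. Let $\xi_i=1$ if $i\in V$, and $\xi_i=-1$ otherwise. Let $\Delta$ be the diagonal matrix whose entry at $v$ is $kM/n$ plus the number of light edges at $v$, and put $\tilde Y_i=\Delta^{-1/2}Y_i\Delta^{-1/2}$.

Each $Y_i$ comes from a matching, so $\sum_i\tilde Y_i^2$ is diagonal. Its entry at $v$ is the sum of $1/(\Delta_{vv}\Delta_{uu})$ over the light edges $\{v,u\}$, which is at most $n/(kM)$. Moreover, for every $V$ the matrix $\Delta^{1/2}Q\Delta^{1/2}$ is positive semidefinite with trace at most $3kM$. Therefore
\[ 2(S_{\rm in}-S_{\rm out})=\operatorname{tr}\Big(Q\sum_i\xi_iY_i\Big)\le3kM\,\Big\|\sum_i\xi_i\tilde Y_i\Big\|. \]
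By Theorem~\ref{thm:khin} and \eqref{eq:sizes}, the expectation of this norm over $V$ is at most $\sqrt{2n\ln(2n)/(kM)}=o(1)$. Thus $\E S_{\rm out}\ge2\beta kM$. It follows that, in expectation, at least $\beta kM$ light edges $(s,u)$ have their label outside $V$ and satisfy $Q(s,u)\ge\beta$.

For such an edge $e\in E_i$ we have $\Pr[x'_u=x_u\mid x'_s=x_s]\ge Q(s,u)^2\ge\beta^2$. So $m_i$ belongs to
\[ F_e=\big\{f_e(x_P,x_s,b):\Pr[x'_u=b\mid x'_s=x_s]\ge\beta^2\big\}. \]
This set has at most $\beta^{-2}$ elements, and for fixed $V$ it is determined by $x_P$, $x_s$ and $m_V$. Put $F_e=\emptyset$ for labels in $V$, and order the message symbols with those in $V$ first. If $K\ge\beta^{-2}B_{\beta/4}$, then Claim~\ref{clm:hint}, applied for each $V$, bounds the expected number of these edges by $\beta kM/2$. This is a contradiction, so $K<\beta^{-2}B_{\beta/4}=O(1)$.
\end{proof}

The bound in Claim~\ref{clm:const} depends only on $q,\delta,\eps$. Choosing $c_0$ larger than it, and large enough for the estimates above, proves Theorem~\ref{thm:q}.

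\begin{thebibliography}{AGKM23}
\small

\bibitem[AD21]{AD21} S.~Arunachalam and J.~F. Doriguello. Matrix hypercontractivity, streaming algorithms and LDCs: the large alphabet case. arXiv:2109.02600, 2021.

\bibitem[AGKM23]{AGKM23} O.~Alrabiah, V.~Guruswami, P.~K. Kothari, and P.~Manohar. A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation. In \emph{STOC}, 2023.

\bibitem[BGT17]{BGT17} A.~Bhattacharyya, S.~Gopi, and A.~Tal. Lower bounds for 2-query LCCs over large alphabet. In \emph{APPROX-RANDOM}, 2017.

\bibitem[BHHT25]{BHHT25} G.~Bodwin, B.~Haeupler, D.~E. Hershkowitz, and Z.~Tan. Simple length-constrained expander decompositions. Preprint, 2025.

\bibitem[BRW08]{BRW08} A.~Ben-Aroya, O.~Regev, and R.~de Wolf. A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs. In \emph{FOCS}, 2008.

\bibitem[CGKS98]{CGKS98} B.~Chor, O.~Goldreich, E.~Kushilevitz, and M.~Sudan. Private information retrieval. \emph{Journal of the ACM}, 45(6), 1998.

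\bibitem[DG16]{DG16} Z.~Dvir and S.~Gopi. 2-server PIR with subpolynomial communication. \emph{Journal of the ACM}, 63(4), 2016.

\bibitem[DS07]{DS07} Z.~Dvir and A.~Shpilka. Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits. \emph{SIAM Journal on Computing}, 36(5), 2007.

\bibitem[FIKW22]{FIKW22} I.~Fosli, Y.~Ishai, V.~I. Kolobov, and M.~Wootters. On the download rate of homomorphic secret sharing. In \emph{ITCS}, 2022.

\bibitem[GK73]{GK73} R.~L. Graham and D.~J. Kleitman. Increasing paths in edge ordered graphs. \emph{Periodica Mathematica Hungarica}, 3, 1973.

\bibitem[GKST06]{GKST06} O.~Goldreich, H.~Karloff, L.~J. Schulman, and L.~Trevisan. Lower bounds for linear locally decodable codes and private information retrieval. \emph{Computational Complexity}, 15(3), 2006.

\bibitem[HW18]{HW18} B.~Hemenway and M.~Wootters. Linear-time list recovery of high-rate expander codes. \emph{Information and Computation}, 261, 2018.

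\bibitem[JM25]{JM25} O.~Janzer and P.~Manohar. A $k^{q/(q-2)}$ lower bound for odd query locally decodable codes from bipartite Kikuchi graphs. In \emph{FOCS}, 2025.

\bibitem[KT00]{KT00} J.~Katz and L.~Trevisan. On the efficiency of local decoding procedures for error-correcting codes. In \emph{STOC}, 2000.

\bibitem[KW04]{KW04} I.~Kerenidis and R.~de Wolf. Exponential lower bound for 2-query locally decodable codes via a quantum argument. \emph{Journal of Computer and System Sciences}, 69(3), 2004.

\bibitem[RWZ20]{RWZ20} N.~Ron-Zewi, M.~Wootters, and G.~Z\'emor. Linear-time erasure list-decoding of expander codes. arXiv preprint, February 2020.

\bibitem[SJ17]{SJ17} H.~Sun and S.~A. Jafar. The capacity of private information retrieval. \emph{IEEE Transactions on Information Theory}, 63(7), 2017.

\bibitem[SJ20]{SJ20} H.~Sun and S.~A. Jafar. On the capacity of locally decodable codes. \emph{IEEE Transactions on Information Theory}, 66(10), 2020.

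\bibitem[Tro15]{Tro15} J.~A. Tropp. An introduction to matrix concentration inequalities. \emph{Foundations and Trends in Machine Learning}, 8(1--2), 2015.

\bibitem[TSC19]{TSC19} C.~Tian, H.~Sun, and J.~Chen. Capacity-achieving private information retrieval codes with optimal message size and upload cost. \emph{IEEE Transactions on Information Theory}, 65(11), 2019.

\bibitem[Woo12]{Woo12} D.~P. Woodruff. A quadratic lower bound for three-query linear locally decodable codes over any field. \emph{Journal of Computer Science and Technology}, 27(4), 2012.

\bibitem[WW05]{WW05} S.~Wehner and R.~de Wolf. Improved lower bounds for locally decodable codes and private information retrieval. In \emph{ICALP}, 2005.

\end{thebibliography}

\appendix
\section{Alphabets of bounded size}\label{app:bounded}

It remains to prove Lemma~\ref{lem:bounded}. The proof combines the smoothing of \cite{KT00} with the standard matrix argument. We write it out because we need it for adaptive decoders that output lists.

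\restate{Lemma~\ref{lem:bounded}}{If $\cC$ has a $(\delta,\eps,\rho)$-list decoder, then $k\le200K^4\ln(4nK)/(\eps\delta)^2$.}

\begin{proof}
Fix $i$. With coins $r$, the decoder reads a symbol $a$ at position $s(r)$, reads a symbol $b$ at position $u(r,a)$, and outputs $\Lambda(r,a,b)$. Call a position $v$ \emph{crowded} if
\[ \Pr_r[s(r)=v]+\Pr_{r,a}[u(r,a)=v]>\frac2{\delta n}, \]
where $a$ is uniform in $\Sigma$. At most $\delta n$ positions are crowded.

Modify the decoder so that, in place of a query to a crowded position, it reads a uniformly random position and proceeds with the answer $0$. On $x$, the new decoder behaves as the old one does with the crowded positions blanked. So its list contains $m_i$ with probability at least $\rho+\eps$. We keep the notation $s,u,\Lambda$ for the new decoder. Its second position is either uniform, or an uncrowded position that the old decoder would read after the answer $a$ or $0$. Hence for all $v$ and $a$,
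\[ \Pr_r[s(r)=v]\le\frac3{\delta n},\qquad\Pr_r[u(r,a)=v]\le\frac1n+\frac{4K}{\delta n}\le\frac{5K}{\delta n}. \]

Let $Y_i$ be the adjacency matrix of the weighted bipartite graph in which the weight between $(s,a)\in L\times\Sigma$ and $(u,b)\in R\times\Sigma$ is
\[ \Pr_r\big[s(r)=s,\ u(r,a)=u,\ m_i\in\Lambda(r,a,b)\big]. \]
This matrix depends only on $m_i$. Its row sums, and hence its norm, are at most $5K^2/(\delta n)$. If $\chi$ is the indicator vector of the states of $x$, then $\chi^TY_i\chi\ge2(\rho+\eps)$, whereas $\chi^T(\E Y_i)\chi\le2\rho$. Summing over $i$ and using \eqref{eq:khin},
\[ 2\eps k\le2n\cdot\frac{10K^2}{\delta n}\sqrt{2k\ln(4nK)}. \]
Rearranging gives the lemma.
\end{proof}

\end{document}
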